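\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{assumption}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}[remark]{Example}

\begin{document}
\title{Isoperimetry for independent random variables\\ with arbitrary tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In any finite product of weighted manifolds, unions of half-spaces
$\{\sum\phi_k(x_k)>s\}$ solve the isoperimetric problem, up to universal
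factors on the volume and on the boundary measure. Under a doubling condition
we also find the optimal way to tensorise isoperimetric inequalities. It is
given by one explicit formula, which is valid for light and heavy tails and is
sharp up to constants in every dimension and at every volume.
\end{abstract}

\section{Introduction}
Our subject is the isoperimetric problem for product probability measures and
the Euclidean product distance; see \cite{rob} for a survey. Write $I_\mu(t)$
for the least boundary measure of a set of measure $t$. Given
$\mu_1,\dots,\mu_n$, one would like to know the order of magnitude of $I_\mu$
for $\mu=\mu_1\otimes\dots\otimes\mu_n$, with constants which do not depend
on $n$.

For some measures the dimension plays no role. Bobkov and Houdr\'e \cite{bh}
proved that Cheeger's inequality tensorises up to a universal constant. Similar
results hold for profiles between the exponential and the Gaussian ones
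\cite{bcr07,mil}. An observation of Talagrand \cite{tal} rules this out for
heavier tails. Barthe, Cattiaux and Roberto \cite{bcr05} studied that case by
means of weak Poincar\'e inequalities. For a smoothed version $\tilde m_\alpha$
of the law $dm_\alpha=\alpha(1+|x|)^{-1-\alpha}dx/2$, for $t\le1/2$ and
$n\ge\log_2(1/t)$, they obtained
$$c_\alpha\,t\,(t/n)^{2/\alpha}\le I_{\tilde m_\alpha^n}(t)\le
C_\alpha\,t\,\log(1/t)^{1+1/\alpha}\,n^{-1/\alpha}.$$
The true order $t(t/n)^{1/\alpha}$ was later reached through weak Cheeger
inequalities \cite{bob,cggr,grs}. Each of these methods is sharp for profiles of
a particular shape. Recently Yu \cite{yu1} proved a lower bound for powers of a
manifold with non-negative Bakry--\'Emery curvature, which is asymptotically
exact for small volumes. Exact values are known in special situations, see
\cite{yu2} and the references there. The comparison theorems of
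\cite{bar,ros} reduce lower bounds to products of model measures, whose profile
then remains to be found. To our knowledge, no two-sided estimate with constants
independent of $n$ was available for general factors, or even for general
unimodal laws on the line.

\medskip
We give two answers. The first one needs no assumption on tails, curvature or
regularity of the profiles. Call \emph{half-space} a set of the form
$$\{x;\ \phi_1(x_1)+\dots+\phi_n(x_n)>s\},$$
where the $\phi_k$ are measurable with values in $[-\infty,+\infty)$. We show
that any set can be replaced by a union of half-spaces of comparable measure,
whose boundary measures add up to at most a universal multiple of its own
(Theorem~\ref{th:half}). The profile of the product can then be read from a
recursion which involves one factor at a time (Theorem~\ref{th:crit}).

The second answer is explicit. Assume that $I_{\mu_k}(u)\ge uh_k(u)$ for
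$u\le1/2$, where $uh_k(u)$ is non-decreasing and doubling. Consider the boxes
$\prod(0,u_k)$ of the unit cube such that
$$\prod_k u_k\le t\qquad\text{and}\qquad\sum_{k;\,u_k<1}h_k(u_k)^2\le\lambda^2,$$
and let $\Lambda(t)$ be the infimum of the $\lambda$ for which their union has
volume at least $t$. Then $I_\mu(t)\ge c\,t\Lambda(t)$
(Theorem~\ref{th:tens}). The reverse inequality holds for the corresponding
even unimodal measures on the line (Theorem~\ref{th:line}). Both constants
depend only on the doubling constant.

\medskip
Several of our tools are classical. We condition on the coordinates one after
the other, as in Marton's approach to concentration \cite{mar}, and we turn the
conditional laws into a random product measure, as in the decoupling of tangent
sequences \cite{dg}. A function which is first quadratic and then linear
already governs the arguments of \cite{tal,bh}. Level sets of sums are known to
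be asymptotically extremal in large deviation regimes \cite{abs,yu1}. For the
edge boundary in product graphs, which is a sum over the coordinates, a general
lower bound was obtained by entropy in \cite{ds}. The new point here is a way
of cutting each factor with no loss at all on the volume
(Lemma~\ref{lem:cut}). A loss by a constant factor would be raised to the
power $n$.

Section 2 deals with conditional densities. Section 3 contains the theorem on
half-spaces and Section 4 the resulting criterion. The tensorisation theorem is
proved in Section 5 and its converse in Section 6. In the last section we work
out two families of laws which combine light and heavy behaviour.

\medskip
Each $M_k$ is a connected Riemannian manifold, not necessarily complete, and
$\mu_k$ is a probability measure on $M_k$ with a positive continuous density.
We equip $M=\prod M_k$ with the product metric and with $\mu=\bigotimes\mu_k$.
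The boundary measure is the weighted perimeter
$$\per(A)=\inf\Big\{\liminf_j\int|\nabla F_j|\,d\mu;\ F_j\text{ locally
Lipschitz},\ F_j\to\one_A\text{ in }L^1(\mu)\Big\},$$
and $I_\mu(t)=\inf\{\per(A);\ \mu(A)=t\}=I_\mu(1-t)$. The perimeter is at most
the Minkowski content used in \cite{bcr05}, so our lower bounds apply to the
latter too. It is subadditive under unions and satisfies the co-area formula
$\int|\nabla f|\,d\mu=\int\per(f>s)\,ds$, see \cite{afp}. The letters $c,C$
denote positive universal constants which may change from line to line, and
subscripts indicate a dependence on parameters.

A \emph{test function} on $M_k$ or $M$ is a bounded function $\chi\ge0$ with
positive integral and integrable weak gradient. We write
$\bar\chi=\chi/\int\chi$. Partitions of unity are always finite and made of
test functions. For $s\ge0$ let
$$\psi(s)=\sup_{0\le v\le1}\Big(vs-\frac{v^2}2\Big),$$
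which equals $s^2/2$ for $s\le1$ and $s-1/2$ for $s\ge1$. For $K\ge1$ and
$a_k\ge0$,
\begin{equation}\label{eq:psi}
K\psi(s)\le\psi(Ks)\le K^2\psi(s),\qquad
\Big(\sum a_k^2\Big)^{1/2}\le\frac12+\sum\psi(a_k),
\end{equation}
where the last bound comes from the choice $v_k=a_k/(\sum a_i^2)^{1/2}$. The
\emph{energy} at scale $\lambda>0$ and the \emph{volume} of a test function are
$$\En_\lambda(\chi)=\int_{\chi>0}\psi\Big(\frac{|\nabla\chi|}{\lambda\chi}\Big)
\,\bar\chi,\qquad V(\chi)=\Big(\int\sqrt{\bar\chi}\Big)^2,$$
the integrals being taken against $\mu_k$ or $\mu$. By the Cauchy--Schwarz
inequality, $V(\chi)$ is at most the measure of $\{\chi>0\}$. For
$G=\bar\chi_1\otimes\dots\otimes\bar\chi_n$ we have, using \eqref{eq:psi},
\begin{equation}\label{eq:prod}
V(G)=\prod V(\chi_k),\qquad
\int|\nabla G|\,d\mu\le\lambda\Big(\frac12+\sum\En_\lambda(\chi_k)\Big).
\end{equation}

\section{Conditional densities}
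Let $F$ be a bounded probability density on $M$ and let $X$ have law $F\mu$.
We denote by $f_k$ the density, with respect to $\mu_k$, of $X_k$ given
$X_1,\dots,X_{k-1}$. It is a random function on $M_k$, and
$F(X)=\prod f_k(X_k)$. We first show that a set of small perimeter provides
conditional densities of small total energy.

\begin{proposition}\label{prop:cond}
Let $\mu(A)=t>0$, $\per(A)<\lambda t$ and $\varepsilon\in(0,1)$. There is a
probability density $F$, which is a test function bounded away from zero, such
that
$$F\le\frac{1+\varepsilon}t,\qquad
\PP\Big(F(X)<\frac{1-\varepsilon}t\Big)\le\varepsilon,$$
and such that $\PP\big(\sum_k\En_\lambda(f_k)>R\big)\le3/\sqrt R$ for all
$R\ge1$.
\end{proposition}

\begin{proof}
Take a nearly optimal sequence $F_j$ in the definition of $\per(A)$, truncate
$F_j$ to $[1/j,1]$ and normalise it. For a suitable large $j$ this gives a
density $F$ with the first two properties and with
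$\int|\nabla F|\,d\mu\le\lambda$.

Let $Z_k=\int F\,d\mu_{k+1}\cdots d\mu_n$ and
$$a_k=\frac{|\nabla_kZ_k|}{\lambda Z_k},\qquad v_k=\min(a_k,1),\qquad
\sigma_k=\one_{v_1^2+\dots+v_{k-1}^2\le R}.$$
Consider the vector field $\xi$ whose $k$-th component has the direction of
$\nabla_kZ_k$ and length $\sigma_kv_k$. This component depends only on
$x_1,\dots,x_k$, and $|\xi|^2\le R+1$. Therefore
$$\lambda\,\E\sum_k(\sigma_kv_ka_k)(X)=\int\langle\xi,\nabla F\rangle\,d\mu
\le\lambda\sqrt{R+1}.$$
If $\sigma_n=0$ then $\sum\sigma_kv_ka_k\ge\sum\sigma_kv_k^2>R$. So this
happens with probability at most $\sqrt{R+1}/R$. Next, $\psi(a_k)\le v_ka_k$,
the conditional expectation of $\psi(a_k(X))$ given $X_1,\dots,X_{k-1}$ is
$\En_\lambda(f_k)$, and $\sigma_k$ depends only on these coordinates. Hence
$\E\sum\sigma_k\En_\lambda(f_k)\le\sqrt{R+1}$. By Markov's inequality, the
probability to be estimated is at most $2\sqrt{R+1}/R\le3/\sqrt R$.
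\end{proof}

We shall combine this with a discrete form of Lenglart's inequality
\cite{len}. Let $e_k\ge0$ be adapted to a filtration $(\cF_k)$ and put
$c_k=\E(e_k|\cF_{k-1})$. Since $\sum e_k\one_{c_1+\dots+c_k\le R}$ has
expectation at most $R$,
\begin{equation}\label{eq:leng}
\PP\Big(\sum e_k>R'\Big)\le\PP\Big(\sum c_k>R\Big)+\frac R{R'}.
\end{equation}

\medskip
Next we attach a random product density to $F$. Say that a partition of unity
$(\chi_j)$ of $M_k$ \emph{fits} a probability density $f$ if
\begin{equation}\label{eq:fit}
\sum_jV(\chi_j)\int f^2\chi_j\,d\mu_k\le1.
\end{equation}
Suppose that a partition which fits $f_k$ has been chosen, as a measurable
function of $X_1,\dots,X_{k-1}$. Our choices will be explicit. Using
independent randomness, select the index $j$ with probability $\chi_j(X_k)$,
and set
$$g_k=\bar\chi_j,\qquad r_k=\int f_kg_k\,d\mu_k,\qquad
G=g_1\otimes\dots\otimes g_n,\qquad r=r_1\cdots r_n.$$
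Let $\cF_k$ be generated by the first $k$ coordinates and the first $k$ indices.
Given $\cF_{k-1}$, the density of $X_k$ is still $f_k$, and the index $j$ has
probability $\int f_k\chi_j\,d\mu_k$.

\begin{lemma}\label{lem:mart}
One has $\E[V(G)F(X)]\le1$, $\E\,r\le\sup F$, and $\E[G(y)/r]\le1$ for every
$y\in M$.
\end{lemma}

\begin{proof}
Condition on $\cF_{k-1}$ and put $p_j=\int f_k\chi_j\,d\mu_k$,
$q_j=\int\chi_j\,d\mu_k$. Then $r_k=p_j/q_j$ when $j$ is selected. The
conditional expectation of $V(g_k)f_k(X_k)$ is the left-hand side of
\eqref{eq:fit}. Those of $r_k/f_k(X_k)$ and of $g_k(y_k)/r_k$ are respectively
$$\sum_j\frac{p_j}{q_j}\int_{f_k>0}\chi_j\,d\mu_k\le1\qquad\text{and}\qquad
\sum_{j;\,p_j>0}\chi_j(y_k)\le1.$$
So the three products over $k$ have expectation at most 1. The second one is
$r/F(X)$, which gives the bound on $\E\,r$.
\end{proof}

When $F$ is close to $\one_A/t$, the first inequality says that $G$ lives on a
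set of measure at most about $t$. The other two say that the various values of
$G$ together occupy a measure at least about $t$.

\section{Half-spaces}

\begin{theorem}\label{th:half}
There are universal constants $c,C>0$ such that, for every measurable
$A\subset M$ with $0<\mu(A)\le1/2$, one can find half-spaces $H_1,\dots,H_m$
with
$$c\,\mu(A)\le\mu\Big(\bigcup_jH_j\Big)\le\frac32\,\mu(A)\qquad\text{and}\qquad
\sum_j\per(H_j)\le C\,\per(A).$$
\end{theorem}

The main step is the construction of fitting partitions with small energy.

\begin{lemma}\label{lem:cut}
Let $f$ be a probability density on $M_k$ which is a test function bounded away
from zero. There is a partition of unity $(\chi_j)$ which fits $f$ and
satisfies, for all $\lambda>0$,
$$\sum_j\En_\lambda(\chi_j)\int f\chi_j\,d\mu_k\le C\,\En_\lambda(f).$$
\end{lemma}

\begin{proof}
In this proof $\E$ and $\PP$ refer to the measure $f\mu_k$. Let $a$ be the
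smallest median of $\log f$ and let $z=(\log f-a)/\delta$, where
$\delta\in(0,1)$ is a universal constant to be chosen. For
$j\in\mathbb Z+\frac12$ set
$$\varphi_j(z)=\cos\Big(\frac\pi2(z-j)\Big)\one_{|z-j|<1},\qquad
\chi_j=\varphi_j(z)^2.$$
Then $\sum\chi_j=1$, and we keep the finitely many $\chi_j$ with positive
integral.

On $\{\chi_j>0\}$ we have
$|\nabla\chi_j|/\chi_j\le\frac{\pi}{\delta\varphi_j}|\nabla f|/f$ and
$\int f\bar\chi_j\,d\mu_k\le e^{2\delta}f$. Each point lies in at most two of
these sets. So \eqref{eq:psi} gives the energy bound with constant
$2e^{2\delta}(\pi/\delta)^2$.

It remains to prove \eqref{eq:fit}. Its $j$-th term is
$$T_j=\frac{\E[\varphi_j^2e^{\delta z}]\ \big(\E[\varphi_je^{-\delta z}]\big)^2}
{\E[\varphi_j^2e^{-\delta z}]}.$$
Let $\kappa=\E\min(z^2,1)$. We claim that, with constants independent of
$\delta$,
\begin{equation}\label{eq:two}
\sum_j(\E\varphi_j)^2\le1-c\kappa,\qquad
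\sum_jT_j\le\sum_j(\E\varphi_j)^2+C\delta\kappa.
\end{equation}
The lemma follows by taking $\delta$ small.

For real $z,z'$ one has
$$\sum_j\varphi_j(z)\varphi_j(z')\le\cos\Big(\frac\pi4\min(|z-z'|,2)\Big).$$
Indeed the sum equals $\cos(\frac\pi2(z-z'))$ if $z,z'$ lie in the same interval
$[j,j+1]$. It equals $\varphi_j(z)\varphi_j(z')$ if they lie in the two
intervals which meet at $j$, and it vanishes otherwise. Now let $z'$ be an
independent copy of $z$. Since 0 is a median, given $z$ we have
$|z-z'|\ge|z|$ with probability at least $1/2$. Taking expectations gives the
first part of \eqref{eq:two}.

For the second part, note that $T_j$ is unchanged if $z$ is replaced by $z-j$ in
the exponentials. Hence
$$T_j\le e^{4\delta}(\E\varphi_j)^2\le(\E\varphi_j)^2+C\delta\,\E\varphi_j^2.$$
This is enough if $\kappa\ge1/100$. It also handles all the indices
$j\ne\pm\frac12$, because their $\E\varphi_j^2$ add up to at most
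$\PP(|z|>\frac12)\le4\kappa$.

So let $\kappa<1/100$, $j=\pm\frac12$ and $\varphi=\varphi_j$. For $i=1,2$ put
$\ell_i(\theta)=\log\E[\varphi^ie^{\theta z}]$. Since
$\PP(|z|\le\frac14)\ge\frac12$, we have $\E\varphi^i\ge c$. Since $\varphi$ is
supported in $[-\frac32,\frac32]$, it follows that
$0\le\ell_i''(\theta)\le C\kappa$ for $|\theta|\le1$. Let $\hat z$ be the
truncation of $z$ to $[-1,1]$. As $\varphi$ is Lipschitz,
$$\E[\varphi^iz]=\varphi(0)^i\,\E\hat z+O(\kappa),\qquad
\E\varphi^i=\varphi(0)^i+O(\sqrt\kappa),\qquad \E\hat z=O(\sqrt\kappa).$$
Thus $\ell_i'(0)=\E\hat z+O(\kappa)$ for both values of $i$. The terms in
$\E\hat z$ cancel in
$$\log T_j=\ell_2(\delta)-\ell_2(-\delta)+2\ell_1(-\delta)
=2\log\E\varphi+O(\delta\kappa).$$
This proves \eqref{eq:two}.
\end{proof}

The next lemma passes from densities to sets.

\begin{lemma}\label{lem:cover}
Let $t,a\in(0,1)$. Let $Q$ be a finite measure of total mass at least $at$ on a
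family of probability densities $G$ on $M$, which are test functions with
$$V(G)\le\frac54t,\qquad\int|\nabla G|\,d\mu\le\lambda.$$
Assume that $\int G(y)\,dQ(G)\le1$ for all $y$. Then there are finitely many sets
$H_j=\{G_j>s_j\}$, with $G_j$ in the family and $s_j>0$, such that
$$\frac{at}{50}\le\mu\Big(\bigcup H_j\Big)\le\frac32t,\qquad
\sum\per(H_j)\le90\lambda t.$$
\end{lemma}

\begin{proof}
Fix $G$, draw $s>0$ with density $\mu(G>s)$, and let $H=\{G>s\}$. Then
$\E[\one_H/\mu(H)]=G$. By concavity of the square root and by the co-area
formula,
$$\E\sqrt{\mu(H)}=\int\E\sqrt{\frac{\one_H}{\mu(H)}}\,d\mu\le\sqrt{V(G)},
\qquad\E\,\frac{\per(H)}{\mu(H)}\le\lambda.$$
Call $H$ good if $0<\mu(H)\le3t/2$ and $\per(H)\le30\lambda\mu(H)$. This has
probability at least $1-\sqrt{5/6}-1/30>1/20$.

If $\mu(S)\le at/50$, some good set satisfies $\mu(H\setminus S)>\mu(H)/2$.
Otherwise we would have
$$\mu(S)\ge\int\!\!\int_SG\,d\mu\,dQ
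=\int\E\,\frac{\mu(H\cap S)}{\mu(H)}\,dQ\ge\frac{at}{40}.$$
We choose good sets one by one, as long as their union $S$ has measure less than
$at/50$. The next set is required to satisfy $\mu(H\setminus S)>\mu(H)/2$, and
to have at least half the supremum of the measures of such good sets. If this
went on forever, some good set $H^*$ would be eligible for the final union, hence
at every step. Each step would then add at least $\mu(H^*)/4$ to the measure,
which is impossible.

If the last set has measure at least $at/50$, we keep it alone. Otherwise we
keep all the sets, and their union has measure at most $at/25$. In both cases
$\sum\mu(H_j)\le2\mu(\bigcup H_j)\le3t$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:half}]
Let $t=\mu(A)$. We may assume that $\per(A)$ is finite, and it is positive since
$M$ is connected. Apply Proposition~\ref{prop:cond} with $\lambda=2\per(A)/t$
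and $\varepsilon=1/100$, and construct $G$ and $r$ with the partitions of
Lemma~\ref{lem:cut}. Then
$\E(\En_\lambda(g_k)|\cF_{k-1})\le C\En_\lambda(f_k)$. By \eqref{eq:leng} there
is a universal $R_0\ge1$ such that $\sum\En_\lambda(g_k)\le R_0$ with
probability at least $99/100$. By Lemma~\ref{lem:mart}, $V(G)F(X)\le6/5$ with
probability at least $1/6$. So the event
$$\Omega=\Big\{V(G)<\frac54t,\ \sum\En_\lambda(g_k)\le R_0\Big\}$$
has probability at least $\frac16-\frac2{100}>\frac17$. By the Cauchy--Schwarz
inequality and Lemma~\ref{lem:mart},
\begin{equation}\label{eq:mass}
\E\,\frac{\one_\Omega}r\ge\frac{\PP(\Omega)^2}{\E\,r}\ge\frac t{50}.
\end{equation}
Let $Q$ be the image under $G$ of the measure $\one_\Omega r^{-1}\PP$. We have
$\int G(y)\,dQ\le1$ by Lemma~\ref{lem:mart}, and
$\int|\nabla G|\,d\mu\le2R_0\lambda$ on $\Omega$ by \eqref{eq:prod}. So
Lemma~\ref{lem:cover} applies. The sets $\{G>s\}$ are half-spaces, with
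$\phi_k=\log g_k$.
\end{proof}

\section{A criterion on the factors}
The preceding argument also computes the profile. Fix $\lambda>0$ and define
functions of $e\in\R$ and $T>0$ by $W_{n+1}^\lambda(e,T)=\one_{e>0,\,T>1}$ and
$$W_k^\lambda(e,T)=\sup_{(\chi_j)}\ \sum_j\Big(\int\chi_j\,d\mu_k\Big)\,
W_{k+1}^\lambda\Big(e-\En_\lambda(\chi_j),\frac T{V(\chi_j)}\Big),$$
where the supremum runs over the partitions of unity of $M_k$. Each step
involves a single factor and two real parameters. Set
$$L(t)=\inf\big\{\lambda>0;\ W_1^\lambda(1,5t/4)\ge t/50\big\}.$$

\begin{theorem}\label{th:crit}
For all $t\in(0,1/2]$,
$$c\inf_{ct\le s\le3t/2}I_\mu(s)\le t\,L(t)\le C\,I_\mu(t).$$
\end{theorem}

\begin{proof}
Let $\mu(A)=t$ and keep the notation of the previous proof. Put
$\lambda'=2R_0\lambda$, so that $\sum\En_{\lambda'}(g_k)\le1/2$ on $\Omega$ by
\eqref{eq:psi}. The functions $W_k^{\lambda'}$ are lower semi-continuous, hence
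Borel. By their definition,
$$\frac1{r_1\cdots r_k}\,W_{k+1}^{\lambda'}\Big(1-\sum_{i\le k}\En_{\lambda'}(g_i),
\ \frac{5t/4}{V(g_1)\cdots V(g_k)}\Big),\qquad0\le k\le n,$$
is a supermartingale. Its last term is at least $\one_\Omega/r$. So
\eqref{eq:mass} gives $L(t)\le\lambda'=4R_0\per(A)/t$.

Conversely, let $W_1^\lambda(1,5t/4)\ge t/50$. Unfolding the recursion with
nearly optimal partitions, we find a finite family of products
$\chi=\chi_1\otimes\dots\otimes\chi_n$ with the following properties. Their sum
is at most 1, their integrals add up to at least $t/100$, and each one satisfies
$V(\chi)<5t/4$ and $\sum\En_\lambda(\chi_k)<1$. We conclude by \eqref{eq:prod}
and Lemma~\ref{lem:cover}, giving the mass $\int\chi\,d\mu$ to $\bar\chi$.
\end{proof}

If the volume is only bounded from above, neither unions nor the recursion are
needed. Let $\Phi(t)=\inf_{0<s\le t}I_\mu(s)/s$ be the Cheeger constant of small
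sets. Let $L_0(t)$ be the infimum of the $\lambda$ for which there are test
functions $\chi_k$ on $M_k$ with $\sum\En_\lambda(\chi_k)\le1$ and
$\prod V(\chi_k)\le5t/4$.

\begin{corollary}
For $t\in(0,1/2]$ one has $c\,\Phi(3t/2)\le L_0(t)\le C\,\Phi(t)$. Moreover
there is a half-space $H$ with $0<\mu(H)\le3t/2$ and
$\per(H)\le C\,\Phi(t)\mu(H)$ whenever $\Phi(t)>0$.
\end{corollary}

\begin{proof}
For $s\le t$ we have $L_0(t)\le L_0(s)\le L(s)\le CI_\mu(s)/s$. For the other
assertions take a good level set of $\bar\chi_1\otimes\dots\otimes\bar\chi_n$,
as in the proof of Lemma~\ref{lem:cover}.
\end{proof}

\begin{remark}
In this generality the volume is only prescribed up to a universal factor, and
we do not claim that one half-space is enough in Theorem~\ref{th:half}. In the
next two sections the volume is prescribed exactly.
\end{remark}

\section{Tensorisation}
We now suppose that only an isoperimetric inequality is known for each factor.

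\begin{assumption}[D]
The functions $J_k:(0,1/2]\to(0,+\infty)$ are continuous and non-decreasing, and
$J_k(2u)\le D\,J_k(u)$ for all $u\le1/4$ and all $k$.
\end{assumption}

Set $J_k(u)=J_k(1/2)$ for $u\in[1/2,1]$, and $h_k(u)=J_k(u)/u$. No monotonicity
of $h_k$ is required. Note that $h_k(u)\le C_{K,D}\,h_k(v)$ when
$1/K\le u/v\le K$.

A \emph{box} is a set $B=\prod_{k\le n}(0,u_k)$ with $0<u_k\le1$. Its
\emph{proper sides} are the $u_k$ which are less than 1, and $N(B)$ is their
number. We write $|\cdot|$ for Lebesgue measure and
$$\cost(B)=\Big(\sum_{k;\,u_k<1}h_k(u_k)^2\Big)^{1/2}.$$
A box is $(\lambda,t)$-\emph{admissible} if $\cost(B)\le\lambda$ and $|B|\le t$.
Let $\mathcal U(\lambda,t)$ be the union of these boxes, and
$$\Lambda(t)=\inf\big\{\lambda>0;\ |\mathcal U(\lambda,t)|\ge t\big\}.$$

\begin{theorem}\label{th:tens}
Assume Hypothesis $(D)$ and that $I_{\mu_k}\ge J_k$ on $(0,1/2]$ for all $k$.
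Then
$$I_\mu(t)\ge c_D\,t\,\Lambda(t),\qquad t\in(0,1/2].$$
\end{theorem}

We begin by checking that $\Lambda$ tolerates an error by a constant factor on
each proper side.

\begin{lemma}\label{lem:stab}
Let $t\le1/2$ and $K\ge1$. Consider a family of boxes with $\cost(B)\le\lambda$,
$N(B)\ge1$ and $|B|\le tK^{N(B)}$. If their union $S$ satisfies $|S|\ge t/K$,
then $\Lambda(t)\le C_{K,D}\,\lambda$.
\end{lemma}

\begin{proof}
Let $R=\lceil2K\rceil$ and replace each side $u$ by $\min(Ru,1)$. The new union
has volume $\PP(U/R\in S)$, where $U$ is uniform in the cube. We estimate it by
the argument of Bollob\'as and Thomason \cite{bt}. The coordinatewise minimum of
$R$ independent copies of $U$ is stochastically larger than $U/R$, and $S$ is a
decreasing set. Hence
$$\PP(U/R\in S)\ge1-(1-t/K)^R\ge1-e^{-2t}\ge t.$$
If all the new boxes have volume at most $t$, we are done. Otherwise let $B$ be
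a box whose dilation is too large. Replace its proper sides $u$ by
$\min(\theta u,1)$, where $\theta$ runs from $1/K$ to $R$. For some $\theta$ the
volume is exactly $t$, and this single box gives the conclusion.
\end{proof}

The next lemma plays the part of Lemma~\ref{lem:cut}. Like the
measure-capacity criterion of \cite{bcr05}, it relies on a geometric sequence
of level sets.

\begin{lemma}\label{lem:side}
There are universal constants $\gamma\in(0,1)$ and $K\ge1$ with the following
property. Under the assumptions of Theorem~\ref{th:tens}, let $f$ be a
probability density on $M_k$ which is a test function. Let $\phi$ be the
non-increasing rearrangement of $\sqrt f$ on $(0,1)$, and let $U$ have density
$\phi^2$. One can draw, given $U$, a number $u\ge U$ in
$\{1,\frac12,\frac14,\dots\}$ such that
$$\E\Big[\psi\Big(\frac{h_k(u)}\lambda\Big)\one_{u<1}\Big]\le CD^2\,\En_\lambda(f),
\qquad\E\Big[\big(\phi(U)^2\,u\,K^{-\one_{u<1}}\big)^\gamma\Big]\le1.$$
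\end{lemma}

\begin{proof}
Write $h=h_k$ and $a=\phi(1/2)$. For $i\ge1$ let
$$b_i=\phi(2^{-i-1})-\phi(2^{-i}),\qquad
b_i'=\phi(1-2^{-i})-\phi(1-2^{-i-1}),$$
and put $d_i=2^{-i}(b_i^2+b_i'^2)$ and $d=\sum d_i$. Since $s\phi(s)^2\le1$, we
have $a^2\le2$ and $2^{-i}b_i^2\le2$.

Let us first show that
\begin{equation}\label{eq:di}
\sum_id_i\,\psi\big(h(2^{-i})/\lambda\big)\le D^2\,\En_\lambda(f).
\end{equation}
Let $\alpha<\beta$ be the two values of $\phi$ which define a non-zero $b_i$ or
$b_i'$, and let $Y=\{\alpha<\sqrt f<\beta\}$. Then $\mu_k(Y)\le2^{-i}$. For
$s\in(\alpha,\beta)$, the set $\{\sqrt f>s\}$ or its complement has measure
between $2^{-i-1}$ and $2^{-i}$. So its perimeter is at least
$2^{-i}h(2^{-i})/D$. Take $v=\tau(1-\alpha/\sqrt f)$ in the definition of $\psi$,
with $\tau\in[0,1]$. The co-area formula gives
\begin{align*}
\int_Y\psi\Big(\frac{|\nabla f|}{\lambda f}\Big)f\,d\mu_k
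&\ge\int_Y\Big(\frac\tau\lambda\big|\nabla(\sqrt f-\alpha)^2\big|
-\frac{\tau^2}2(\sqrt f-\alpha)^2\Big)d\mu_k\\
&\ge2^{-i}(\beta-\alpha)^2\Big(\frac{\tau h(2^{-i})}{D\lambda}-\frac{\tau^2}2\Big).
\end{align*}
We optimise in $\tau$, use \eqref{eq:psi} and sum over the disjoint sets $Y$.
This proves \eqref{eq:di}.

For $s\in(2^{-j-1},2^{-j}]$ with $j\ge1$, let $i(s)$ be the smallest $i\le j$
which maximises $b_i2^{(j-i)/8}$. Then
$$0\le\phi(s)-a\le\sum_{i\le j}b_i\le C\,b_{i(s)}2^{(j-i(s))/8}.$$
With $S_i=\{s\le1/2;\ i(s)=i\}$, summing a geometric series yields
\begin{equation}\label{eq:hardy}
\int_{S_i}(\phi-a)^p\le C\,2^{-i}b_i^p,\qquad p=2,4.
\end{equation}
The same argument applies on $(1/2,1)$ with the $b_i'$, so that
$\int_0^1(\phi-a)^2\le Cd$.

We can now define $u$ given $U=s$. If $s>1/2$, then $u=1$. If $s\le1/2$ and
$\phi(s)>2a$, then $u=2^{-i(s)}$. In the remaining case we share out the weight
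$\phi(s)^2$ as follows. The value $2^{-i(s)}$ receives $(\phi(s)-a)^2$. In
addition, each value $2^{-i}\ge s$ with $i\ge1$ receives $b_i'^2$. The value 1
receives the rest. This is possible because $\sum b_i'^2\le a^2$ and
$(\phi-a)^2+a^2\le\phi^2$ on $(0,1/2]$.

By \eqref{eq:hardy}, $\PP(u=2^{-i})\le4\int_{S_i}(\phi-a)^2+2^{-i}b_i'^2\le Cd_i$.
So the first assertion follows from \eqref{eq:di}. On the other hand
$(\phi(s)-a)^2\ge\sum_ib_i^2\one_{s\le2^{-i-1}}$, whence
$$\PP(u<1)\ge\int_0^{1/2}(\phi-a)^2+\sum_i2^{-i}b_i'^2\ge\frac d2.$$
Let $w=\min(\phi,2a)^2$. Bounding its variance by $\int(w-a^2)^2$, we get
$\int w^2\le1+9a^2\int(\phi-a)^2\le1+Cd$. Using \eqref{eq:hardy} with $p=4$,
$$\E[\phi(U)^2u]\le\int_0^1w^2+16\sum_i2^{-i}\int_{S_i}(\phi-a)^4\le1+C_0d$$
for a universal $C_0$. Choose $\gamma$ and $K$ such that
$\gamma C_0=(1-\gamma)/4$ and $K^\gamma=2^{1-\gamma}$. By H\"older's inequality,
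the second expectation in the statement is at most
$(1+C_0d)^\gamma(1-d/4)^{1-\gamma}\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tens}]
Let $\mu(A)=t$ and $\per(A)<\lambda t$. Define $\varepsilon$ by
$4\varepsilon=1-(4/5)^\gamma$, so that $\varepsilon<1/20$, and take $F$ from
Proposition~\ref{prop:cond}. With independent uniform variables $\omega_k$ on
$(0,1)$, consider the ranks
$$U_k=\mu_k\big(f_k>f_k(X_k)\big)+\omega_k\,\mu_k\big(f_k=f_k(X_k)\big).$$
If the same formulas were applied to a point with law $\mu$ instead of $X$, the
vector $U=(U_k)$ would be uniform in the cube. Hence the density of $U$ is at
most $\sup F\le2/t$. Given the past, $U_k$ has density $\phi_k^2$, where
$\phi_k$ is the rearrangement of $\sqrt{f_k}$, and $\phi_k(U_k)^2=f_k(X_k)$
almost surely.

Draw $u_k$ from $U_k$ by Lemma~\ref{lem:side} and let $B=\prod(0,u_k)$. Then
$U\in B$ almost surely, and successive conditioning gives
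$$\E\Big[\big(F(X)\,|B|\,K^{-N(B)}\big)^\gamma\Big]\le1.$$
So $F(X)|B|K^{-N(B)}\le5/4$ with probability at least $4\varepsilon$. By
Lemma~\ref{lem:side}, Proposition~\ref{prop:cond}, \eqref{eq:leng} and
\eqref{eq:psi}, we have $\cost(B)\le C_D\lambda$ with probability at least
$1-\varepsilon$. Also $F(X)\ge(1-\varepsilon)/t$ with probability at least
$1-\varepsilon$. Thus, with probability at least $2\varepsilon$, the point $U$
belongs to a box such that
$$\cost(B)\le C_D\lambda,\qquad|B|\le\frac32\,tK^{N(B)}.$$
The union of these boxes therefore has volume at least $\varepsilon t$. They
satisfy $N(B)\ge1$ since $3t/2<1$, and so $|B|\le t(2K)^{N(B)}$.
Lemma~\ref{lem:stab} gives $\Lambda(t)\le C_D\lambda$.
\end{proof}

\section{Measures on the line}
In this section $M_k$ is a symmetric open interval, possibly $\R$, and the
density $\rho_k$ of $\mu_k$ is even and non-increasing in $|x|$. We define $J_k$
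by
$$J_k\big(\mu_k([x,+\infty))\big)=\rho_k(x),\qquad x\in M_k,\ x\ge0.$$
Every positive continuous non-decreasing $J_k$ arises in this way, by setting
$x=\int_u^{1/2}dv/J_k(v)$. So the next result shows that
Theorem~\ref{th:tens} is optimal up to its constant, for every choice of the
$J_k$, of $n$ and of $t$.

\begin{theorem}\label{th:line}
If these functions $J_k$ satisfy Hypothesis $(D)$, then
$$c_D\,t\,\Lambda(t)\le I_\mu(t)\le C_D\,t\,\Lambda(t),\qquad t\in(0,1/2].$$
\end{theorem}

The lower bound is immediate. Let $u\le1/2$ and $\mu_k([x,+\infty))=u/2$. A set
of finite perimeter in $M_k$ is, up to a null set, a locally finite union of
intervals. If it has no boundary point in $[-x,x]$, its measure is less than $u$
or more than $1-u$. Hence $I_{\mu_k}(u)\ge J_k(u/2)\ge J_k(u)/D$, and
Theorem~\ref{th:tens} applies to the functions $J_k/D$.

For the upper bound we use sets which are symmetric in each coordinate. By
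reflection, and by the change of variables $s_k=2\mu_k([|x_k|,+\infty))$, we may
then assume that $M_k=(0,1)$ with Lebesgue measure and
$$|\nabla f|^2=\sum_k\tilde J_k(s_k)^2(\partial_kf)^2,\qquad
\tilde J_k(s)=2J_k(s/2).$$
We keep this setting until the end of the proof. A union of admissible boxes is
not itself a good competitor, since its perimeter involves the sum of the $h_k$
rather than their Euclidean norm. We shall round it off by the construction of
Section~2.

\begin{lemma}\label{lem:step}
Let $f$ be a non-increasing probability density on $M_k=(0,1)$ which is a step
function with finitely many jumps, all at points $2^{-i}$. There is a partition
of unity $(\chi_j)$ which fits $f$ and satisfies
$$\sum_j\En_\lambda(\chi_j)\int f\chi_j\le\frac{C_D}{\lambda^2}\,\Delta_k(f),
\qquad\Delta_k(f):=\sum_{0<u<1}u\,h_k(u)^2\big(f(u^-)-f(u^+)\big).$$
Moreover the sum of $\int f^2\chi_j$, over those $\chi_j$ which are not
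identically zero on $(3/4,1)$, is at most $1$.
\end{lemma}

\begin{proof}
Let $\theta$ be uniform in $(0,1)$. Cut $(0,1)$ into the intervals $P$ on which
$\lfloor\log f+\theta\rfloor$ is constant, the value $-\infty$ being allowed.
For each cut point $u$ and each interval $P$ put
$$\beta_u(s)=\cos^2\Big(4\pi\,\frac{s-u}u\Big)\one_{|s-u|<u/8},\qquad
\chi_P=\one_P\Big(1-\sum_u\beta_u\Big).$$
The $\beta_u$ have disjoint supports, and these functions form a partition of
unity. Only finitely many such partitions occur. We multiply each one by its
probability and collect all the resulting functions. Since $V$ and
$\En_\lambda$ are invariant under scaling, it is enough to prove the three
bounds on average over $\theta$.

Let $P_u$ be the interval whose right end is the cut point $u$. It contains
$(u/2,u)$. By monotonicity of $f$,
$$V(\beta_u)\int f^2\beta_u\le\frac u4\cdot2\int_{P_u}f^2\beta_u
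\le|P_u|\int_{P_u}f^2\beta_u.$$
As $V(\chi_P)\le|P|$, the left-hand side of \eqref{eq:fit} is at most
$\sum_P|P|\int_Pf^2$. Let $f(s),f(s')>0$ and $\tau=|\log f(s)-\log f(s')|$.
Then $s$ and $s'$ lie in the same interval with probability $(1-\tau)_+$. By
symmetry,
$$\E\sum_P|P|\int_Pf^2=\iint_{f(s)f(s')>0}f(s)f(s')\,(1-\tau)_+\cosh\tau\
ds\,ds'\le1.$$

Next, $\En_\lambda(\chi)\le2\lambda^{-2}\int|\nabla\sqrt\chi|^2/\int\chi$. A cut
point $u$ affects three functions, and contributes at most $C_D\,uh_k(u)^2$ to
$\int|\nabla\sqrt\chi|^2$ for each of them. Where one of them is positive we have
$f\le ef(u^-)$. Finally, a jump point $u$ is a cut point with probability
$$\min\Big(1,\log\frac{f(u^-)}{f(u^+)}\Big)\le2\Big(1-\frac{f(u^+)}{f(u^-)}\Big).$$
This gives the energy bound.

The only function which is not zero on $(3/4,1)$ is $\chi_P$ for the rightmost
interval $P$. A point $s$ with $f(s)>0$ lies in that interval with probability
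at most $f(1^-)/f(s)\le1/f(s)$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:line}]
Assume first that $t\le10^{-6}$. Let $T=5000\,t$ and $\lambda>\Lambda(T)$. By
Lemma~\ref{lem:stab}, $\Lambda(T)\le C_D\Lambda(t)$. So it is enough to find a
set of measure $t$ and perimeter at most $C_D\lambda t$.

Round the sides of the $(\lambda,T)$-admissible boxes up to powers of 2. If all
the rounded boxes have volume at most $T$, add them one by one until their union
has volume at least $T/2$. Otherwise take one which is too large, and halve one
by one the sides that were proper before rounding, until its volume is at most
$T$. In both cases we obtain a finite union $A$ of dyadic boxes of cost at most
$C_D\lambda$, with $m=|A|\in[T/2,3T/2]$.

Let $F=\one_A/m$. Its conditional densities $f_k$ are of the type considered in
Lemma~\ref{lem:step}. For $s\in A$, let $l_k(s)$ be the length of the section of
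$A$ through $s$ in direction $k$. The functional $\Delta_k$ is linear and
$\E f_k$ is the $k$-th marginal of $F$. Therefore
$$\E\,\Delta_k(f_k)=\frac2m\int_Ah_k(l_k)^2\,\one_{l_k/2<s_k<l_k<1}\,ds.$$
Fix $s\in A$ and one of our dyadic boxes $B$ containing $s$. Whenever
$l_k/2<s_k<l_k<1$, the $k$-th side of $B$ is equal to $l_k$. So the integrands
add up to at most $\cost(B)^2$, and $\E\sum\Delta_k(f_k)\le C_D\lambda^2$.

Construct $G$ and $r$ with the partitions of Lemma~\ref{lem:step}. Then
$\E\sum\En_\lambda(g_k)\le C_D$. Let $\Omega_0$ be the event that no $g_k$ is
identically zero on $(3/4,1)$. The last assertion of the lemma gives
$\E[\one_{\Omega_0}F(X)]\le1$, that is $\PP(\Omega_0)\le m\le1/100$. Together with
Lemma~\ref{lem:mart}, this shows that the event
$$\Omega=\Big\{V(G)\le\frac65m,\ \sum\En_\lambda(g_k)\le100\,C_D\Big\}
\setminus\Omega_0$$
has probability at least $1/7$. As in \eqref{eq:mass},
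$\E[\one_\Omega/r]\ge m/50$. Lemma~\ref{lem:cover} now provides finitely many
sets $H_j$ with
$$\Big|\bigcup H_j\Big|\ge\frac m{2500}\ge t,\qquad
\sum\per(H_j)\le C_D\lambda t,$$
and each $H_j$ is contained in $\{s_{k_j}\le3/4\}$ for some index $k_j$.

Apply to $H_j$ the map which multiplies $s_{k_j}$ by $\theta\in(0,1]$. No new
boundary appears, because $H_j$ stays away from the face $s_{k_j}=1$. The
$k_j$-th component of the Euclidean normal area element is unchanged, the other
ones are multiplied by $\theta$, and $\tilde J_{k_j}$ is non-decreasing. So the
perimeter does not increase. The measure of the union is continuous in $\theta$
and tends to 0 with $\theta$. Hence it takes the value $t$.

Assume now that $10^{-6}<t\le1/2$, and let $\lambda>\Lambda(t)$. Put
$v_k=\sup\{u<1;\ h_k(u)\le\lambda\}$, with $\sup\emptyset=0$. Every admissible
box lies in one of the sets $\{s_k<v_k\}$, so $\sum v_k\ge t$. Select indices
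whose $v_k$ are positive and add up to a number in $[t,2]$. The union of the
corresponding sets $\{s_k<\theta v_k\}$ has measure at least $1-e^{-2t}\ge t$ for
$\theta=2$. So it has measure $t$ for some $\theta\le2$. Its perimeter is then
at most $\sum2J_k(v_k)\le4\lambda\le C\lambda t$.
\end{proof}

Below, $\asymp$ means equality up to factors independent of $n$ and $t$. If all
the $h_k$ are changed by a bounded factor, so is $\Lambda$.

\begin{example}
Suppose that all the $h_k$ are non-increasing. This is the case for even
log-concave laws, for which $J_k$ is concave and $D=2$. An admissible box can be
enlarged to volume $t$ at no extra cost, so that
$$\Lambda(t)=\inf\{\cost(B);\ |B|=t\}.$$
For the uniform measure on the cube one finds
$I_\mu(t)\asymp t\min_{1\le k\le n}\sqrt k\,t^{-1/k}$. Suppose moreover that
$h_k=h$, and that $h(u)^2/\log(e/u)$ is non-decreasing up to a constant factor.
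Then $\Lambda(t)\asymp h(t)$, since $\sum_{u_k<1}\log(e/u_k)\ge\log(e/t)$. This
is the dimension free behaviour found in \cite{bh,bcr07,mil}.
\end{example}

\begin{example}\label{ex:heavy}
Suppose that $h_k=h$ is non-decreasing on $(0,1/2]$. The $n$ boxes with a single
proper side of length $\min(2t/n,t)$ cover a volume at least $t$. If
$\lambda<h(t/n)/2$, there is $v<t/n$ such that every admissible box has a side at
most $v$, and so $|\mathcal U(\lambda,t)|<t$. Hence $\Lambda(t)\asymp h(t/n)$.
For the laws $m_\alpha$ and $d\nu_p=c_pe^{-|x|^p}dx$, $p\in(0,1)$, of
\cite{bcr05} we get
$$I_{m_\alpha^n}(t)\asymp t\,(t/n)^{1/\alpha},\qquad
I_{\nu_p^n}(t)\asymp t\,\big(\log(n/t)\big)^{1-1/p},$$
in agreement with \cite{cggr}.
\end{example}

\section{Power tails with a second scale}
We end with two families for which $h$ is not monotone. All the constants in
this section are universal. Student's law $\tau_d$ has density proportional to
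$(1+x^2/d)^{-(d+1)/2}$. It goes from the Cauchy law to the Gaussian one as $d$
increases from 1 to infinity.

\begin{proposition}
For all $d\ge1$, $n\ge1$ and $t\in(0,1/2]$,
$$I_{\tau_d^n}(t)\asymp t\,\min\Big(\sqrt{\log(1/t)},\ \sqrt d\,(t/n)^{1/d}\Big).$$
\end{proposition}

\begin{proof}
Let $\rho$ be the density and $u=\tau_d([x,+\infty))$. The derivative of
$\rho(x)(1+x^2/d)/x$ is $-\rho(x)(1+x^{-2})$, and $\rho\asymp1$ on $[0,2]$. So for
$x\ge0$,
$$h(u)=\frac{\rho(x)}u\asymp\frac{1+x}{1+x^2/d},\qquad
u\asymp\frac{(1+x^2/d)^{-(d-1)/2}}{1+x}.$$
For $x\le\sqrt d$ this gives $\log(e/u)\asymp1+x^2$ and $u^{1/d}\asymp1$. For
$x\ge\sqrt d$ it gives $u^{1/d}\asymp\sqrt d/x$. Hence $D\le C$, and we may
compute $\Lambda$ with
$$h(u)=\min\big(\sqrt{\log(e/u)},\ \sqrt d\,u^{1/d}\big).$$
For the upper bound use either one box with a single proper side $t$, or the
boxes of Example~\ref{ex:heavy}. Conversely, let $\lambda$ be less than both
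$\sqrt{\log(e/t)}$ and $\sqrt d\,(t/n)^{1/d}$. An admissible box satisfies
$\sum_{u_k<1}\log(e/u_k)>\lambda^2$. So it must have a side with
$\sqrt d\,u_k^{1/d}\le\lambda$. Therefore
$|\mathcal U(\lambda,t)|\le n(\lambda/\sqrt d)^d<t$.
\end{proof}

In particular, for large $d$, sets of measure $1/2$ keep a boundary measure
bounded away from zero exactly as long as $n^{1/d}=O(\sqrt d)$.

For the second family one has to use many boxes, each with several proper sides.
Let $\pi_R$ be the law on $(-R,R)$ with density proportional to $(1+|x|)^{-2}$.

\begin{proposition}
For all $R\ge1$, $n\ge1$ and $t\in(0,1/2]$,
$$I_{\pi_R^n}(t)\asymp t\,\min_{1\le k\le n}\ \sqrt k\,
\max\Big(\frac1R,\ \frac1{R^2t^{1/k}},\ \frac kn\,t^{1/k}\Big).$$
\end{proposition}

\begin{proof}
Here $J(u)\asymp(u+1/R)^2$. So $D\le C$, and we may take
$h(u)=\max(u,1/(R^2u))$. The maximum in the statement is the least value of $h$
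on the interval $[\frac knt^{1/k},t^{1/k}]$. Denote by $\Theta$ the minimum over
$k$.

Up to a factor 4, this minimum is attained at some $k\le\log_2(1/t)$. For such a
$k$, let $u$ minimise $h$ on the above interval. Form $k$ disjoint blocks of
$\lfloor n/k\rfloor$ coordinates, and take the boxes with one proper side of
length $\min(4u,t^{1/k})$ in each block. Either each of them has volume $t$, or
their union has volume at least $(1-\exp(-2t^{1/k}))^k\ge t$. Thus
$\Lambda(t)\le C\Theta$.

Conversely, let $\lambda=c\,\Theta$ with $c$ small, and consider the admissible
boxes with exactly $k$ proper sides. Their cost is at least $\sqrt k/R$. By the
inequality of arithmetic and geometric means, it is also at least
$\sqrt k/(R^2t^{1/k})$. So they can exist only if
$\lambda\le ck^{3/2}t^{1/k}/n$. Since $h(u)\ge u$, they lie in $\binom nk$
cylinders over $k$-dimensional Euclidean balls of radius $\lambda$. Their union
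has volume at most
$$\Big(\frac{en}k\Big)^k\Big(\frac{\sqrt{2\pi e}\,\lambda}{\sqrt k}\Big)^k
\le3^{-k}\,t.$$
Summing over $k$ gives $|\mathcal U(\lambda,t)|<t$, so $\Lambda(t)\ge c\,\Theta$.
\end{proof}

\end{document}
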